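# Higman embeddings that preserve dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a finitely generated group embeds in a group with a finite classifying space if and only if it is recursively presented and has finite cohomological dimension. This also characterises the finitely generated subgroups of fundamental groups of closed aspherical manifolds. More precisely, a group with a recursive $n$-dimensional classifying space embeds in a group with a finite $n$-dimensional one; the case $n=2$ is a theorem of Sapir. We also prove that every countable group of finite cohomological dimension embeds in a group of type $FP$ of the same dimension, and hence in a Poincaré duality group.

## 1. Introduction

A group is of *type $F$* if it has a finite classifying space. It is of *type $FP(R)$* if the trivial module $R$ has a finite-length resolution by finitely generated projective modules over the group ring; $FP$ means $FP(\mathbb Z)$. We write cd and gd for cohomological and geometric dimension. One is finite if and only if the other is [4, VIII.7]. A simplicial complex is *recursive* if its vertices are natural numbers and an algorithm lists its simplices. Recursive presentations may have countably many generators.

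### Previous results

Higman [10] proved that a finitely generated group embeds in a finitely presented group if and only if it is recursively presented. Leary [15] proved that every countable group $G$ embeds in a group of type $FP_2$, which can be chosen of cohomological dimension at most $\operatorname{cd}G+5$.

Both proofs use Higman's rope trick, which Fournier-Facio and Zaremsky [8] showed cannot reach type $FP_3$. By other methods, Bartholdi and Mikhailov [1] extended the two embedding theorems to types $F_n$ and $FP_n$. OpenAI [20] constructed a group of type $F_\infty$ containing every finitely presented group, and the appendix of [1] embeds every countable group in a group of type $FP_\infty$.

These recent constructions use universal groups, which have infinite cohomological dimension. They leave open the question of which groups embed in groups of type $F$ or $FP$. The main known result on that question is due to Sapir [21]: a finitely generated group with a recursive aspherical presentation embeds in a group with a finite aspherical presentation. This concerns dimension two.

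### New results

**Theorem A.** *Let $G$ be a countable group and $n\ge2$.*

1. *If $G$ has a recursive classifying space of dimension at most $n$, then $G$ embeds in a group with a finite classifying space of dimension at most $n$.*
2. *If $G$ is recursively presented and $\operatorname{gd}G\le n$, then $G$ embeds in a group with a finite classifying space of dimension at most $n+1$.*

**Theorem B.** *For each $n\geq 2$ there is a group $\Lambda_n$, with a finite classifying space of dimension at most $n$, that has the following property. Let $R$ be a subring of $\mathbb Q$ or a field $\mathbb F_p$, and let $G$ be a countable group with $\operatorname{cd}_RG\le n$. Then $G$ embeds in $\Gamma=\Lambda_n/N$ for some $R$-acyclic normal subgroup $N$. In particular, $\Gamma$ is of type $FP(R)$ and $\operatorname{cd}_R\Gamma\le n$.*

**Corollary C.**

1. *For a finitely generated group $G$, the following are equivalent: $G$ is recursively presented and $\operatorname{cd}G<\infty$; $G$ embeds in a group of type $F$; $G$ embeds in the fundamental group of a closed aspherical manifold.*
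2. *For a countable group $G$, the following are equivalent: $\operatorname{cd}G<\infty$; $G$ embeds in a group of type $FP$ of the same cohomological dimension; $G$ embeds in a Poincaré duality group.*
3. *Every countable locally finite group embeds in a group of type $FP(\mathbb Q)$.*

Kropholler [13] proved that a group of type $FP_\infty$ with finite rational cohomological dimension has a bound on the orders of its finite subgroups; see also [16]. By (3), the finiteness hypothesis cannot be replaced by its rational version.

Theorem A cannot be improved in either of two natural directions.

**Theorem D.**

1. *For each $n\ge2$, some finitely generated recursively presented group of geometric dimension $n$ embeds in no group with a finite $n$-dimensional classifying space.*
2. *No recursively presented group of finite cohomological dimension contains every group with a finite $3$-dimensional classifying space.*

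### Method

We work with *safe* maps, those for which pushing out along any map to an aspherical space gives an aspherical space. The notion is related to the aspherical relative presentations of Bogley and Pride [3], and to the congruence extension property used in [21]. There are two main constructions.

- An infinite complex whose face maps are given by finitely many affine functions of one integer maps safely to a finite complex of the same dimension (§3). The construction is a twisted relative of Davis's reflection trick [6].
- There is a version of the Kan–Thurston construction [12, 18] for which every inclusion of subcomplexes is safe (§4).

Together these give Theorem B. Obtaining groups of type $FP$ from acyclic covers goes back to Bestvina–Brady [2] and Leary [14]. For Theorem A we also use counter machines, encoded by prime powers as in Minsky [19] and Conway [5]. None of the embedding theorems listed under previous results is used.

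## 2. Safe maps

Spaces are CW complexes and need not be connected. *Aspherical* means that every component is aspherical, and *$\pi_1$-injective* means injective on $\pi_1$ at every basepoint. Acyclic spaces are nonempty. We use three standard facts.

**(W) Whitehead's gluing theorem** [9, §1.B]. Let $U=U_1\cup U_2$ be a union of subcomplexes. Suppose that $U_1$, $U_2$ and $U_1\cap U_2$ are aspherical, and that both inclusions $U_1\cap U_2\to U_i$ are $\pi_1$-injective. Then $U$ is aspherical and both inclusions $U_i\to U$ are $\pi_1$-injective.

**(P) Projections.** When $D^j\times F$ is attached to a space along $S^{j-1}\times F$, we may replace $F$ by a homotopy equivalent complex without changing the homotopy type of the result. In particular, let $W$ be a subcomplex of a product $A\times A'$ of countable complexes. Over each open cell $e$ of $A$ it has the form $e\times F$, and we call $F$ the fibre. By induction over skeleta, $W\to A$ is a homotopy equivalence if all fibres are contractible. Likewise it is a homology isomorphism if all fibres are acyclic.

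**(T) Triangulations** [9, §2.C]. A finite or countable complex is homotopy equivalent to a finite or countable simplicial complex of the same dimension. Let $f:M\to V$ be a map from a finite $\Delta$-complex to a finite simplicial complex. Up to homotopy equivalence relative to its ends, the mapping cylinder of $f$ is a finite $\Delta$-complex of dimension at most $\max(\dim M+1,\dim V)$ that has $M$ and $V$ as subcomplexes. To build it, join $M$ to its successive barycentric subdivisions by triangulated collars, and then add the simplicial mapping cylinder of a simplicial approximation to $f$.

**Definition.** A map $f:Z\to Y$ is **safe** if, for every map from $Z$ to an aspherical space $B$, the homotopy pushout $Y\cup^h_ZB$ is aspherical and $B\to Y\cup^h_ZB$ is $\pi_1$-injective.

The map $Z\to B$ need not be $\pi_1$-injective, and $Z$ need not be aspherical. The following properties follow directly from the definition.

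- **(S1)** Homotopy equivalences and composites of safe maps are safe. So is $Z\to Z\sqcup A$ for aspherical $A$.
- **(S2)** If $M\subset W$ is safe and $M\to Z$ is any cellular map, then $Z\subset Z\cup_MW$ is safe.
- **(S3)** If each inclusion in $Y_0\subset Y_1\subset\cdots$ is safe, then so is $Y_0\subset\bigcup Y_i$.
- **(S4)** If $f:Z\to Y$ is safe and $Z$ is aspherical, then $Y$ is aspherical and $f$ is $\pi_1$-injective.

For (S3) use compactness, and for (S4) take $B=Z$.

Safety can be checked locally.

**Lemma 2.1.** *Let $(Y,Z)$ be a CW pair and $P$ a finite poset. For $p\in P$ let $Z_p\subset Z$ be a possibly empty subcomplex with contractible components, such that $Z_q\subset Z_p$ when $q\le p$. Suppose that the cells of $Y\setminus Z$ are labelled by elements of $P$ so that*
$$Y_p=Z_p\cup\{\text{cells with label}\le p\},\qquad L_p=Z_p\cup\{\text{cells with label}<p\}$$
*are subcomplexes. Assume, for every $p$:*

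$(*)$ *if $L_p$ is aspherical, then $Y_p$ is aspherical and $L_p\to Y_p$ is $\pi_1$-injective.*

*Then $Z\subset Y$ is safe.*

*Proof.* For a downward closed set $D\subset P$, put $Z_D=\bigcup_{p\in D}Z_p$. For a complex $B$ containing $Z_D$, let $B[D]$ be $B$ with the cells labelled in $D$ attached. We prove the following by induction on $|D|$.

*For every aspherical $B\supset Z_D$, the complex $B[D]$ is aspherical, and $B[D']\to B[D]$ is $\pi_1$-injective for every downward closed $D'\subset D$.*

This is trivial for $D=\emptyset$. Given $D'\subsetneq D$, choose $p$ maximal in $D\setminus D'$; it is then maximal in $D$. Put $D_1=D\setminus\{p\}$ and $D_0=\{q:q<p\}$, so that $D_1$ contains $D'$ and $D_0$.

By induction, $L_p=Z_p[D_0]$ is aspherical. We have $B[D_0]=B\cup_{Z_p}L_p$, and $Z_p$ has contractible components. So $L_p\to B[D_0]$ is $\pi_1$-injective by (W). By induction, $B[D_1]$ is aspherical and $B[D_0]\to B[D_1]$ is $\pi_1$-injective. Together with $(*)$, this lets us apply (W) to
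$$B[D]=B[D_1]\cup_{L_p}Y_p .$$
Thus $B[D]$ is aspherical and $B[D']\to B[D_1]\to B[D]$ is $\pi_1$-injective. This completes the induction.

Given a map from $Z$ to an aspherical space, make it cellular, let $B$ be its mapping cylinder, and take $D=P$ and $D'=\emptyset$. ∎

## 3. Arithmetic complexes

**Definition.** A $\Delta$-complex $Z$ is **arithmetic** if there is a finite $\Delta$-complex $K$ such that the $k$-simplices of $Z$ are the pairs $(\sigma,z)$, with $\sigma$ a $k$-simplex of $K$ and $z\in\mathbb Z$, and
$$\partial_i(\sigma,z)=(\partial_i\sigma,\ az+b)$$
for integers $a\ge1$ and $b$ that depend only on $\sigma$ and $i$.

**Theorem 3.1.** *Every arithmetic complex $Z$ of dimension at most $n$ admits a safe map to a finite complex of dimension at most $n$.*

*Proof.* A simplex of the barycentric subdivision of $Z$ is given by a simplex $(\sigma,z)$ and a flag of faces of the standard simplex that ends in the whole simplex. Hence the subdivision is again arithmetic. After subdividing twice, we may assume that $K$ is a simplicial complex.

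For nonempty simplices $\sigma\subseteq\tau$ of $K$, write the face of $(\tau,z)$ over $\sigma$ as $(\sigma,a_{\sigma\tau}z+b_{\sigma\tau})$. Then
$$a_{\sigma\tau}=a_{\sigma\rho}\,a_{\rho\tau}\qquad(\sigma\subseteq\rho\subseteq\tau).\tag{1}$$
Let $m$ be the least common multiple of all the $a_{\sigma\tau}$.

*Step 1: local symmetries.* Give $Z$ the cell structure of one further barycentric subdivision. Its simplices are the pairs $(e,z)$, where $e=(\tau_0\subsetneq\dots\subsetneq\tau_k)$ is a chain in $K$ and $(e,z)$ lies in $(\tau_k,z)$.

For a simplex $\sigma$ of $K$, let $Z_\sigma$ be the subcomplex of those $(e,z)$ with $\sigma\subseteq\tau_0$. It is the disjoint union of the dual cones of the simplices over $\sigma$, so its components are contractible. Define
$$t_\sigma(e,z)=\bigl(e,\ z+m/a_{\sigma\tau_k}\bigr)\qquad\text{for }(e,z)\subset Z_\sigma .$$
By (1), we have $a_{\rho\tau}\cdot m/a_{\sigma\tau}=m/a_{\sigma\rho}$ whenever $\sigma\subseteq\rho\subseteq\tau$. So $t_\sigma$ commutes with the face maps and is an automorphism of $Z_\sigma$.

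If $\sigma\subseteq\tau$, then $t_\sigma$ preserves $Z_\tau\subset Z_\sigma$. It commutes with $t_\tau$ there, because for each $e$ both maps translate $z$.

*Step 2: the complex $Y$.* For a chain $c$ of simplices of $K$, put $Z_c=\bigcap_{\sigma\in c}Z_\sigma$, with $Z_c=Z$ for the empty chain. Define
$$Y=\Bigl(\bigsqcup_c Z_c\times[0,1]^c\Bigr)\Big/\sim\ ,$$
where, for $\sigma\in c$,
$$(x,s)\sim(x,s|_{c\setminus\{\sigma\}})\ \text{ if }s_\sigma=0,\qquad (x,s)\sim(t_\sigma x,s|_{c\setminus\{\sigma\}})\ \text{ if }s_\sigma=1 .$$
The maps $t_\sigma$ with $\sigma\in c$ preserve $Z_c$ and commute on it, so the identifications are consistent. Thus $Y$ is a CW complex containing $Z$. Its open cells are the products of an open simplex of $Z_c$ with $(0,1)^c$.

*Step 3: $Z\subset Y$ is safe.* Let $P$ be the set of nonempty simplices of $K$, ordered by reverse inclusion. Label each cell with $c\ne\emptyset$ by the smallest simplex in $c$.

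In the notation of Lemma 2.1, $L_\sigma$ consists of $Z_\sigma$ and the cells whose chain is nonempty and consists of simplices properly containing $\sigma$. The formula $(x,s)\mapsto(t_\sigma x,s)$ extends $t_\sigma$ to an automorphism of $L_\sigma$, and $Y_\sigma$ is exactly its mapping torus. So $Y_\sigma$ is a bundle over the circle with fibre $L_\sigma$. Condition $(*)$ follows, and Lemma 2.1 applies.

*Step 4: $Y$ has the homotopy type of a finite complex of dimension at most $n$.* Fix $e=(\tau_0\subsetneq\dots\subsetneq\tau_k)$. The simplices $(e,z)$ lie in $Z_c$ exactly when all members of $c$ are faces of $\tau_0$. Form
$$F_e=\Bigl(\bigsqcup_c\mathbb Z\times[0,1]^c\Bigr)\Big/\sim$$
using these chains $c$ and the identifications of Step 2, with $t_\sigma$ acting on $\mathbb Z$ as translation by $m/a_{\sigma\tau_k}$. The part of $Y$ lying over the interior of $e$ is the product of that interior with $F_e$. So $Y$ is built by attaching $e\times F_e$ along $\partial e\times F_e$, for the finitely many $e$ in order of dimension.

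Let $F'_e\subset F_e$ be the subcomplex given by chains of proper faces of $\tau_0$. Such a chain has at most $\dim\tau_0$ members, so $\dim F'_e\le\dim\tau_0$. The complex $F_e$ is the mapping torus of $t_{\tau_0}$ on $F'_e$.

Since $t_{\tau_0}$ is a nonzero translation of $\mathbb Z$, the group it generates acts freely on the cells of $F'_e$, with finitely many orbits. Hence $F_e$ is an $\mathbb R$-bundle over the finite complex $F'_e/\langle t_{\tau_0}\rangle$, and is homotopy equivalent to it. Finally,
$$\dim e+\dim F'_e\le k+\dim\tau_0\le\dim\tau_k\le n .$$
By (P) and cellular approximation, $Y$ is homotopy equivalent to a finite complex of dimension at most $n$. The theorem follows from (S1). ∎

For example, let $K$ be the boundary of a triangle and $Z=K\times\mathbb Z$. Then $Y$ has the homotopy type of a graph, and in a suitable basis the circles of $Z$ represent the words $x\,a_1^za_2^z\cdots a_6^z$. These are essentially the relators used by Leary [14, 15].

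## 4. Safe acyclic simplices

We first recall Maunder's form [18] of the Kan–Thurston construction. We include the proof because the dimension bound matters.

**Lemma 4.1.** *Let $S$ be a finite simplicial complex. There is a finite CW complex $T(S)$, with cells labelled by the simplices of $S$, such that the cells labelled in any subcomplex $J$ form a subcomplex $T(J)$, and:*

1. *$T(J)$ is aspherical, has the homology of $J$, and has dimension at most $\dim J$;*
2. *$T(J)\to T(J')$ is $\pi_1$-injective whenever $J\subset J'$.*

*In particular, $T$ of a vertex is a point.*

*Proof.* It suffices to arrange, for each simplex $\tau$, that $T(\tau)$ is acyclic and aspherical of dimension at most $\dim\tau$, and that $T(\partial\tau)\to T(\tau)$ is $\pi_1$-injective. Then (1) and (2) follow by induction on the number of simplices. Asphericity and injectivity come from (W). For homology, apply Mayer–Vietoris to a map $T(J)\to J$ that takes each $T(\tau)$ into $\tau$.

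We construct $T$ on the cone $o*S$. Start with the point $T(o)$ and add the simplices $\sigma$ of $S$ in order of dimension. Let $\dim\sigma=k$, and put $A=T(\partial\sigma)$ and $U=T(o*\partial\sigma)$. Then $U$ is acyclic and aspherical of dimension at most $k$, and $A\to U$ is $\pi_1$-injective. Let $T(\sigma)$ be a new copy $U'$ of $U$, attached along $A$. Then
$$T(\partial(o*\sigma))=U\cup_AU' .$$
We need a $\pi_1$-injective cellular map from this complex to a finite acyclic aspherical complex $V$ of dimension at most $k+1$. Its mapping cylinder will be $T(o*\sigma)$.

Let $H$ be the presentation complex of Higman's group
$$\langle a_i\ (i\in\mathbb Z/4)\mid a_i^{-1}a_{i+1}a_i=a_{i+1}^2\rangle .$$
It is acyclic and aspherical, and $a_0$ has infinite order [7].

If $k=0$, take $V$ to be a point. If $k=1$, then $U\cup_AU'\simeq S^1$; take $V=H$ and the loop $a_0$.

If $k\ge2$, then $A$ is connected. Take $V=U\cup_A(A\times H)$. This is acyclic, aspherical by (W), and of dimension at most $k+1$. Define
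$$\pi_1U*_{\pi_1A}\pi_1U'\longrightarrow\pi_1U*_{\pi_1A}(\pi_1A\times\pi_1H)$$
to be the inclusion on the first factor and its conjugate by $a_0$ on the second. This is well defined because $a_0$ centralises $\pi_1A$. It takes reduced words to reduced words, so it is injective. Since $V$ is aspherical, it is induced by a cellular map. ∎

**Proposition 4.2.** *Let $M$ be a nonempty finite $\Delta$-complex of dimension at most $k-1$. Then $M$ is a subcomplex of a finite acyclic $\Delta$-complex of dimension at most $k$ in such a way that the inclusion is safe.*

*Proof.* By (T), it suffices to find a safe map $M\to W$, where $W$ is acyclic and has the homotopy type of a finite complex of dimension at most $k$. For this purpose we may subdivide, so assume that $M$ is simplicial.

Apply Lemma 4.1 to the suspension $S=\{v,w\}*M$, and write $v,w$ also for the points $T(v),T(w)$. Let $P$ be the poset of simplices of $M$ under inclusion, including the empty simplex. Its order complex $|P|$ is a cone on $M$. Put
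$$B_\emptyset=\{w\},\qquad B_\sigma=T(\{v,w\}*\sigma)\quad(\sigma\ne\emptyset).$$
These complexes are acyclic and increase with $\sigma$. Define
$$W=\bigcup_{\sigma_0<\dots<\sigma_j}B_{\sigma_0}\times[\sigma_0,\dots,\sigma_j]\ \subset\ T(S)\times|P| .$$
The projection $W\to|P|$ has acyclic fibres, so $W$ is acyclic.

Now consider the projection $W\to T(S)$. The fibre over a cell $e$ is the order complex of $P_e=\{\sigma:e\subset B_\sigma\}$. For $e=v$ this is the barycentric subdivision of $M$, and we identify $M$ with this fibre. For $e\ne v$, the poset $P_e$ has a least element, namely the intersection of the label of $e$ with $M$. So all other fibres are contractible. By (P), $W$ has the homotopy type of $M$ with one cell attached for each cell $e\neq v$ of $T(S)$. This is a finite complex of dimension at most $k$.

We apply Lemma 2.1 to $(Y,Z)=(W,M)$. Let $Z_\sigma$ be the closed simplex $\sigma\subset M$, and label a cell $e\times[\sigma_0,\dots,\sigma_j]$ with $e\ne v$ by $\sigma_j$. For $\sigma=\emptyset$, the complex $L_\sigma$ is empty and $Y_\sigma$ is a point. For $\sigma\ne\emptyset$, projection gives a map of pairs
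$$(Y_\sigma,L_\sigma)\longrightarrow\bigl(T(\{v,w\}*\sigma),\ T(\{v,w\}*\partial\sigma)\bigr).$$
For both spaces the fibre over $v$ is the simplex $\sigma$, and every other fibre is the order complex of a poset with a least element. So both maps are homotopy equivalences, and $(*)$ follows from Lemma 4.1. ∎

We now define finite acyclic $\Delta$-complexes $\Theta^k$ to replace the standard simplices. Let $\Theta^0$ be a point. Suppose that $\Theta^j$ and its face inclusions are defined for $j<k$. For a $\Delta$-complex $X$ of dimension less than $k$, form $\Theta(X)$ by taking a copy of $\Theta^j$ for each $j$-simplex of $X$ and gluing according to the face maps of $X$. Put $\partial\Theta^k=\Theta(\partial\Delta^k)$, and let $\Theta^k\supset\partial\Theta^k$ be given by Proposition 4.2. The faces of $\Delta^k$ give the face inclusions $\Theta^{k-1}\to\Theta^k$. This defines $\Theta(X)$ for every $X$, with $\dim\Theta(X)\le\dim X$.

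**Proposition 4.3.** *Let $X$ be a countable $\Delta$-complex.*

1. *For every subcomplex $X_0\subset X$, the inclusion $\Theta(X_0)\subset\Theta(X)$ is safe. In particular, $\Theta(X)$ is aspherical.*
2. *There is a map $\Theta(X)\to X$ that induces homology isomorphisms for all local coefficient systems on $X$.*
3. *If $X$ is arithmetic, then so is $\Theta(X)$.*

*Proof.* (1) The complex $\Theta(X)$ is obtained from $\Theta(X_0)$ by successively attaching copies of $\Theta^k$ along $\partial\Theta^k$. Apply (S1)–(S3). For asphericity take $X_0=\emptyset$ and use (S4).

(2) Inductively extend $\partial\Theta^k\to\partial\Delta^k$ to a map $\Theta^k\to\Delta^k$. By induction on $k$ and acyclicity, $(\Theta^k,\partial\Theta^k)\to(\Delta^k,\partial\Delta^k)$ is a homology isomorphism. Local systems on $X$ pull back to constant systems on these pairs. Now induct over the skeleta of $X$.

(3) A simplex of $\Theta(X)$ is a pair $(x,s)$, where $x$ is a $k$-simplex of $X$ and $s$ is a simplex of $\Theta^k$ not in $\partial\Theta^k$. Its $i$th face is $(x',s')$, where $x'$ is $x$ or an iterated face of $x$. Both $s'$ and the face operator giving $x'$ depend only on $s$ and $i$. ∎

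## 5. A universal arithmetic complex

Fix $n\ge2$ and put $\ell=2n+1$. The standard triangulation of $[0,\infty)^\ell$ is the one cut out by the hyperplanes $y_i\in\mathbb Z$ and $y_i-y_j\in\mathbb Z$. Its simplices are the chains $v_0<\dots<v_k$ in $\mathbb N^\ell$, in the coordinatewise order, with $v_k-v_0\in\{0,1\}^\ell$. Let $O$ be its $n$-skeleton.

**Lemma 5.1.** *Every countable simplicial complex $X$ of dimension at most $n$ is homotopy equivalent to a subcomplex of $O$. If $X$ is recursive, the subcomplex can be chosen so that membership in it is decidable.*

*Proof.* List the simplices of $X$ without repetition as $x_0,x_1,\dots$, by an algorithm if $X$ is recursive. A simplex $\xi$ of the barycentric subdivision $X'$ is a chain of simplices of $X$. Let $I(\xi)\subset\{0,\dots,n\}$ be the set of their dimensions, and let $\nu_i(\xi)$ be the index of the member of dimension $i$. Put
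$$C_\xi=\{y\in[0,\infty)^{n+1}:y_i=\nu_i(\xi)\text{ for }i\in I(\xi)\},\qquad X^*=\bigcup_\xi\xi\times C_\xi .$$
The fibres of $X^*\to X'$ are the convex sets $C_\xi$, so $X^*\simeq X$ by (P). Each $\xi\times C_\xi$ has dimension $n$.

Map $X'$ to $\Delta^n$ by sending the barycentre of an $i$-simplex to the vertex $i$. The resulting map $X^*\to\Delta^n\times[0,\infty)^{n+1}$ is an isomorphism onto a union of cells: the first coordinate of an image point determines $I(\xi)$, and the second then determines $\xi$.

Identify $\Delta^n$ with $\{1\ge s_1\ge\dots\ge s_n\ge0\}$. The image becomes a subcomplex of $O$. To decide whether a simplex belongs to it, one need only check whether at most $n+1$ specified simplices $x_j$ have specified dimensions and form a chain. ∎

Let $p_1,p_2,\dots$ be the primes, put $Q=p_1\cdots p_\ell$, and write $p^v=\prod p_i^{v_i}$. Define an arithmetic complex $E$ as follows. For $0\le k\le n$, its $k$-simplices are the symbols
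$$(\mathbf d;z)=(d_1,\dots,d_k;z),\qquad d_i>1,\quad d_1\cdots d_k\mid Q,\quad z\in\mathbb Z .$$
The face $\partial_0$ is $(d_2,\dots,d_k;d_1z)$. The face $\partial_k$ omits $d_k$. For $0<i<k$, the face $\partial_i$ replaces $d_i,d_{i+1}$ by their product. Thus the vertices of $(\mathbf d;z)$ are $z,d_1z,d_1d_2z,\dots$.

For each integer $c$ coprime to $Q$, the map $v\mapsto c\,p^v$ identifies $O$ with a component $E_c$ of $E$. Distinct values of $c$ give distinct components. We identify $O$ with $E_1$.

## 6. Proof of Theorem B

By Proposition 4.3, $\Theta(E)$ is an aspherical arithmetic complex of dimension at most $n$. Theorem 3.1 gives a safe map from it to a finite complex of dimension at most $n$, which is aspherical by (S4). Let $Y_n$ be the component that receives the connected complex $\Theta(O)$, and put $\Lambda_n=\pi_1Y_n$. By Proposition 4.3(1) and (S1),
$$\Theta(X)\to Y_n\ \text{ is safe for every subcomplex }X\subset O.\tag{2}$$

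Let $G$ be countable with $\operatorname{cd}_RG\le n$. We first construct a countable $R$-acyclic free $G$-complex $C$ of dimension at most $n$.

Let $C'$ be the $(n-1)$-skeleton of the universal cover of a countable classifying space $BG$. The $RG$-module $H_{n-1}(C';R)$ is countably generated, and it is projective because $\operatorname{cd}_RG\le n$. Wedge on a countably infinite number of free orbits of $(n-1)$-spheres. By the Eilenberg swindle, the module becomes free. By the Hurewicz theorem and our choice of $R$, each of its elements is a unit multiple of a spherical class. So it has a basis of spherical classes, and attaching free orbits of $n$-cells along this basis gives $C$.

By (T) and Lemma 5.1, $C/G$ is homotopy equivalent to a subcomplex $X\subset O$. The map $X\to BG$ that classifies the cover $C$ is an isomorphism on homology with coefficients in $RG$. By Proposition 4.3(2), so is the composite $\Theta(X)\to BG$.

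Form the homotopy pushout
$$Y^+=Y_n\cup^h_{\Theta(X)}BG,\qquad\Gamma=\pi_1Y^+ .$$
By (2), $Y^+$ is aspherical and $G$ embeds in $\Gamma$. Hence $R\Gamma$ is a free $RG$-module, and excision gives
$$H_*(Y^+,Y_n;R\Gamma)\cong H_*(BG,\Theta(X);R\Gamma)=0,$$
where the middle term is the relative homology of the mapping cylinder.

Let $\widetilde Y$ be the preimage of $Y_n$ in the contractible universal cover of $Y^+$. The last formula says that $\widetilde Y$ is $R$-acyclic. In particular it is connected, so $\Lambda_n\to\Gamma$ is onto, with kernel $N=\pi_1\widetilde Y$. As $\widetilde Y$ is aspherical, $N$ is $R$-acyclic. The cellular chain complex $C_*(\widetilde Y;R)$ is a resolution of $R$, of length at most $n$, by finitely generated free $R\Gamma$-modules. ∎

**Remark.** For an arbitrary countable group $G$, take $X$ homotopy equivalent to the $n$-skeleton of $BG$. The same argument shows that $\widetilde Y$ has no reduced homology below degree $n$. This recovers the embeddings in groups of type $FP_n$ of [15, 1].

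## 7. Proof of Theorem A

Part (1) follows from the next theorem and (S4).

**Theorem 7.1.** *Let $X$ be a recursive simplicial complex of dimension at most $n$, where $n\geq2$. A countably infinite disjoint union of copies of $X$ admits a safe map to a finite complex of dimension at most $n$.*

*Proof.* By Lemma 5.1, we may assume that $X$ is a decidable subcomplex of $O=E_1$. We shall map a union of copies of $X$ safely to an arithmetic complex of dimension at most $n$, and then apply Theorem 3.1.

*Step 1: counter machines.* A counter machine has finitely many states and finitely many counters with values in $\mathbb N$. Each non-halting state $q$ carries one instruction, of one of two forms:

- increment counter $j$ and go to $q'$;
- if counter $j$ is positive, decrement it and go to $q'$, and otherwise go to $q''$.

Such machines compute all recursive functions [19].

For each of the finitely many tuples $\mathbf d$ occurring in $E$, the set
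$$S_{\mathbf d}=\{v\in\mathbb N^\ell:(\mathbf d;p^v)\in X\}$$
is decidable. Choose a machine with $\ell$ input counters, $r\ge1$ work counters, an initial state *start*, and halting states *yes* and *no*, that behaves as follows.

It first tests the work counters in turn. If one is positive, it restores that counter and halts in *no*. Otherwise it copies the input $v$ to work counters, decides whether $v\in S_{\mathbf d}$, clears the work counters, and halts in *yes* or *no* accordingly. Thus every computation from *start* halts with all counters at their initial values. We use the same $r$ for all $\mathbf d$.

*Step 2: arithmetic graphs.* Let $\mathcal G_{\mathbf d}$ be the directed graph with vertices $(q,z)$, where $q$ is a state and $z\in\mathbb Z$. An increment instruction gives the edges $(q,z)\to(q',p_jz)$. A test instruction gives the edges
$$(q,p_jz)\to(q',z),\qquad(q,p_jz+b)\to(q'',p_jz+b)\quad(0<b<p_j).$$
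In each family $z$ ranges over $\mathbb Z$, so the graph is arithmetic.

Each non-halting vertex has exactly one outgoing edge, and halting vertices have none. Hence a component that contains a halting vertex consists of the vertices whose forward path ends there. It is a tree with exactly one halting vertex.

For $z\ne0$, the forward path from $(\mathit{start},z)$ simulates the machine, with counter $j$ equal to the exponent of $p_j$ in $z$. For $z=0$, the first test finds a positive counter and the path ends at $(\mathit{no},0)$. So for every $z$, the path ends at $(\mathit{yes},z)$ or $(\mathit{no},z)$. In particular, distinct start vertices lie in distinct components.

The path ends at *yes* exactly when $z=c\,p^v$, with $v\in S_{\mathbf d}$ and $c$ coprime to $p_1\cdots p_{\ell+r}$. Equivalently, $(\mathbf d;z)$ belongs to $\widehat X$, the union of the copies of $X$ in the components $E_c$ for these values of $c$.

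*Step 3: the arithmetic complex $Z$.* Put $A_k=\Theta^k$ for $k<n$, and $A_n=\partial\Theta^n$. These complexes are aspherical of dimension at most $n-1$. Each $k$-simplex $x$ of $E$ gives a characteristic map
$$\chi_x:A_k\to\Theta(E^{(n-1)}).$$

Start with $\Theta(E^{(n-1)})$. For each tuple $\mathbf d$, of length $k$, do the following.

- Add a copy of $A_k\times\mathcal G_{\mathbf d}$.
- For every $z\in\mathbb Z$, glue $A_k\times\{(\mathit{start},z)\}$ to $\Theta(E^{(n-1)})$ by $\chi_{(\mathbf d;z)}$.
- For every $z\in\mathbb Z$, attach a cone on $A_k\times\{(\mathit{yes},z)\}$.

Call the result $Z$. It has dimension at most $n$. Triangulate the prisms and cones in the standard way. The simplices then fall into finitely many families indexed by $\mathbb Z$. On indices, each face map is the identity or a composite of face maps of $E$ and of the graphs $\mathcal G_{\mathbf d}$. So $Z$ is arithmetic.

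Consider the contribution to $Z$ of a component $\mathcal C$ of $\mathcal G_{\mathbf d}$.

- If $\mathcal C$ contains $(\mathit{start},z)$ and $(\mathbf d;z)\in\widehat X$, then $\mathcal C$ is a tree with one *yes* vertex. Up to homotopy, it attaches a cone along $\chi_{(\mathbf d;z)}$.
- If $\mathcal C$ contains $(\mathit{start},z)$ and $(\mathbf d;z)\notin\widehat X$, then $\mathcal C$ is a tree with no *yes* vertex. It does not change the homotopy type.
- If $\mathcal C$ contains no start vertex, it gives a separate component of $Z$. This is contractible if $\mathcal C$ has a *yes* vertex, and is $A_k\times\mathcal C$ otherwise. In both cases it is aspherical.

For a subcomplex $J\subset\widehat X$, let $J^\dagger$ be $\Theta(J^{(n-1)})$ with a cone attached along $\chi_x$ for every simplex $x$ of $J$. We have shown that
$$Z\simeq\Bigl(\Theta(E^{(n-1)})\cup_{\Theta(\widehat X^{(n-1)})}\widehat X^\dagger\Bigr)\ \sqcup\ (\text{an aspherical complex}).$$
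By Proposition 4.3(1), (S2) and (S1), there is a safe map $\widehat X^\dagger\to Z$.

*Step 4: $\widehat X^\dagger\simeq\widehat X$.* Let $x$ be a closed simplex of $\widehat X$. In $x^\dagger$, collapse the cone belonging to $x$ itself; this cone contains $\Theta(x^{(n-1)})$. What remains is the wedge of the suspensions of the complexes $\Theta(y)$, for the proper faces $y$ of $x$. The suspension of an acyclic complex is contractible. So $x^\dagger$ is contractible.

The assignment $J\mapsto J^\dagger$ preserves unions and intersections. Working up the skeleta, choose a map $\widehat X^\dagger\to\widehat X$ that takes each $x^\dagger$ into $x$. By the gluing lemma for homotopy equivalences and induction over skeleta, it is a homotopy equivalence.

We therefore have a safe map $\widehat X\to Z$, and Theorem 3.1 completes the proof. ∎

Part (2) of Theorem A follows from part (1) and the next lemma.

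**Lemma 7.2.** *If $G$ is recursively presented and $\operatorname{gd}G\le n$, then $G$ has a recursive classifying space of dimension at most $n+1$.*

*Proof.* A *stage* is a finite connected pointed simplicial complex $L$ of dimension at most $n$, with a homomorphism $\phi:\pi_1L\to G$ specified by words in the generators of $G$. A *move* $(L,\phi)\to(L',\phi')$ is a pointed simplicial map $f$ from an iterated barycentric subdivision of $L$ to $L'$ such that $\phi'f_*=\phi$. Equality in $G$ is recursively enumerable, so an algorithm can list all stages and moves.

We consider three kinds of *task* for a move from $(L,\phi)$:

- put a given generator of $G$ in the image of $\phi'$;
- make a given edge loop in $\ker\phi$ null-homotopic in $L'$;
- make a given map $S^k\to L$, with $k\ge2$, null-homotopic in $L'$.

Maps are taken to be piecewise linear with rational data, so they are finite objects. The tasks at a stage can be listed. If a move accomplishes a task, then a search will verify this, by simplicial approximation.

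Any finite set of tasks at any stage is accomplished by some move. Indeed, let $B$ be a simplicial classifying space for $G$ of dimension at most $n$. Realise $\phi$ by a map $L\to B$, and take $L'$ to be a large enough finite connected subcomplex of $B$. An exhaustive search therefore finds such a move, with no need to know $B$.

Starting from a point, we can thus compute a sequence of moves $L_1\to L_2\to\cdots$ in which every task from every stage is eventually pushed forward and accomplished. Then $\varinjlim\pi_1L_i=G$, and $\varinjlim\pi_kL_i=0$ for $k\ge2$. The mapping telescope, triangulated as in (T), is a recursive classifying space of dimension at most $n+1$. ∎

## 8. Consequences and limits

### Proof of Corollary C

We use two forms of Davis's reflection group trick [6, Chapter 11].

- A group of type $F$ is a retract of the fundamental group of a closed aspherical manifold.
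- A group that acts freely and cocompactly on an acyclic complex is a retract of a Poincaré duality group.

(1) Theorem A(2) and the first form give the forward implications. The fundamental group of a closed aspherical manifold is finitely presented and of finite cohomological dimension. So its finitely generated subgroups are recursively presented and of finite cohomological dimension.

(2) If $2\le\operatorname{cd}G=n<\infty$, apply Theorem B with $R=\mathbb Z$. The group $\Gamma$ contains $G$, so $\operatorname{cd}\Gamma=n$. It acts freely and cocompactly on the acyclic complex $\widetilde Y$, so the second form applies. If $\operatorname{cd}G\le1$, then $G$ is free by the Stallings–Swan theorem, and we take $\Gamma$ to be trivial or free of rank two. Conversely, groups of type $FP$, including Poincaré duality groups, have finite cohomological dimension, and so do their subgroups.

(3) A countable locally finite group is an increasing union of finite groups. It therefore acts on a tree with finite stabilisers and has rational cohomological dimension at most one. Apply Theorem B with $R=\mathbb Q$ and $n=2$. ∎

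### Proof of Theorem D(1)

Let $F$ have generators $a_i$ and $c_{i,k}$ for $i,k\ge1$, with a relation $c_{i,k}^k=a_i$ whenever the $i$th Turing machine halts at exactly step $k$. This is a recursive presentation of a free group, and each $a_i$ is nontrivial. The group $G_0=\mathbb Z^{n-1}\times F$ has geometric dimension $n$.

The Higman–Neumann–Neumann construction [11], [17, IV.3] embeds $G_0$ in a two-generator recursively presented group $G$, with computable words for the generators of $G_0$. The group $G$ is an HNN extension of $G_0*\mathbb Z*\mathbb Z$ over free subgroups, so $\operatorname{gd}G=n$.

Suppose that $G\le\pi_1Y$, where $Y$ is a finite aspherical simplicial complex of dimension $n$. Given $i$, search for a pointed simplicial map from a subdivided $n$-torus to $Y$ that induces the inclusion of $\mathbb Z^{n-1}\times\langle a_i\rangle$. Such a map exists because $Y$ is aspherical. The search finds one because equality in $\pi_1Y$ is recursively enumerable. Let $b(i)$ be the number of $n$-simplices in its domain. Then $b$ is a computable function.

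Suppose that machine $i$ halts at step $k$. The map lifts to the cover $Y'$ of $Y$ with fundamental group $\mathbb Z^{n-1}\times\langle c_{i,k}\rangle$. Its image on $\pi_1$ has index $k$ in this group. So it sends the fundamental class to $k$ times a generator of $H_n(Y')\cong\mathbb Z$.

Since $Y'$ has no $(n+1)$-simplices, this equality holds at the level of chains. The image of the fundamental cycle is thus $k$ times a nonzero integral chain, which forces $k\le b(i)$. This would decide the halting problem. ∎

### Proof of Theorem D(2)

Let $U$ be recursively presented with $\operatorname{cd}U<d<\infty$. Then no homomorphism $\mathbb Z^d\to U$ is injective.

Let $M$ be a finite connected simplicial $2$-complex with fundamental group $\mathbb Z^d$. Apply the construction in the proof of Theorem 3.1 to the arithmetic complex $M\times\mathbb Z$. The explicit complex $Y$ of Step 2 is connected, has dimension three, and has a recursive triangulation. The inclusion $M\times\mathbb Z\subset Y$ is safe by Step 3, and $\Lambda=\pi_1Y$ is finitely presented by Step 4.

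Fix a finite presentation of $\Lambda$. Edge loops in $Y$ can be rewritten in its generators by search. So we can compute, uniformly in $z$, homomorphisms $\iota_z:\mathbb Z^d\to\Lambda$ induced by the inclusions $M\times\{z\}\subset Y$.

Since $\Lambda$ is finitely presented and $U$ is recursively presented, an algorithm lists all homomorphisms $\Lambda\to U$. Index them as $\phi_z$ for $z\in\mathbb Z$, allowing repetitions. For each $z$, search for a nonzero $w_z\in\mathbb Z^d$ with $\phi_z\iota_z(w_z)=1$. Take the first coordinate projection $\mathbb Z^d\to\mathbb Z$ that is nonzero on $w_z$. Attach to $Y$ the mapping cylinder of a corresponding map $M\times\{z\}\to S^1$, using a separate circle for each $z$.

The result $X$ is a recursive $3$-complex. By safety, it is aspherical and each of the circles is $\pi_1$-injective. Hence every $\iota_z(w_z)$ is nontrivial in $\pi_1X$.

Any homomorphism $\pi_1X\to U$, composed with $\Lambda\to\pi_1X$, equals some $\phi_z$, and so it kills $\iota_z(w_z)$. Thus $\pi_1X$ does not embed in $U$. By Theorem A(1), $\pi_1X$ embeds in a group with a finite classifying space of dimension at most three. That group does not embed in $U$ either. ∎
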